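\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[all]{xy}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exm}[equation]{Example}

\newcommand{\C}[1]{\mathscr{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\KT}{K^{\triangle}}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\ho}{Ho}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ac}{Ac}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\iso}{iso}
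\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\fib}{fib}

\begin{document}

\title{On the $K$-theory of triangulated categories up to isogeny}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in positive characteristic, algebraic $K$-theory is a functor of triangulated categories up to bounded torsion. For each prime power $q$ and each degree $n$ there is an integer $c$ with the following property: every triangle functor between homotopy categories of stable $\infty$-categories killed by $q$, whether it lifts or not, induces a homomorphism on $K_n$, and these homomorphisms are functorial up to the factor $c$. As applications, we construct a theory with $\QQ_p$ coefficients satisfying the agreement and localization axioms, which Schlichting showed to be incompatible integrally, and we prove Maltsiniotis's comparison and localization conjectures up to bounded torsion. All these statements are about positive characteristic, and the main theorem is false in characteristic zero. The proof combines Freyd's abelian envelope with the behaviour of $K$-theory under infinite products.
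\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The Grothendieck group of a triangulated category $\C T$ has a generator for each object and a relation
$$[Y]=[X]+[Z]$$
for each distinguished triangle $X\to Y\to Z\to\Sigma X$. Any triangle functor therefore induces a homomorphism on $K_0$. Higher $K$-groups are instead defined from a \emph{model} of $\C T$, such as a dg category or a stable $\infty$-category $\C C$ with homotopy category $\ho\C C=\C T$. There may be many models, and a triangle functor need not lift to given ones. The problem of deciding how much of $K_n(\C C)$ belongs to $\C T$ goes back, in degree $1$, to a letter of Grothendieck on determinant functors \cite[Appendix B]{knudsen}.

Neeman showed that the bounded derived category of an abelian category determines its $K$-theory, see \cite{neeman}, and Dugger and Shipley proved a similar result for rings \cite{ds}. Neeman, Garkusha and Maltsiniotis defined $K$-theories directly from a triangulated category, possibly with additional structure \cite{neeman,garkusha,cts,ktdt}. Muro, Tonks and Witte described these theories in degrees $0$ and $1$ by means of universal determinant functors \cite{mtw}. They also found that Neeman's functorial theories, and Maltsiniotis's $K$-theory of strongly triangulated categories, give the wrong $K_1$ for the dual numbers.

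Some failure of this kind is unavoidable. Schlichting \cite{schlichting} observed that, for an odd prime $p$, the stable module categories of $\ZZ/p^2$ and $\FF_p[\varepsilon]/\varepsilon^2$ are equivalent triangulated categories whose models have different $K_4$. He deduced that no functor on triangulated categories satisfies both \emph{agreement} with Quillen's $K$-theory of exact categories and \emph{localization} for Verdier quotients. Muro and Raptis extended this obstruction to derivators \cite{mr}.

Schlichting's categories are killed by $p$, and their $K$-groups differ by $p$-torsion. One could try to avoid the obstruction by inverting $p$, but this is a heavy loss. For instance, it identifies the $K$-theory of a commutative $\FF_p$-algebra with that of its reduction \cite{weibel}. Here we keep the $p$-torsion and only neglect groups of \emph{bounded} exponent. In other words, we work up to \emph{isogeny}, as is done in the study of nilpotent extensions and of $p$-adic $K$-theory \cite{gh,lt,ammn}.

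Our main result, Theorem \ref{main}, says that nothing else needs to be neglected. Fix a power $q$ of $p$ and a degree $n$. There is a power $c$ of $p$, depending only on $q$ and $n$, such that every triangle functor $\Phi\colon\ho\C C\to\ho\C C'$ between categories killed by $q$ induces a homomorphism $\Phi_n\colon K_n(\C C)\to K_n(\C C')$, with
$$\Psi_n\Phi_n=c\cdot(\Psi\Phi)_n,\qquad (\ho F)_n=c\cdot K_n(F).$$
Here $F$ is any functor between models. The models are arbitrary stable $\infty$-categories; they need not be algebraic. These homomorphisms are also compatible with localization sequences. Thus $K_n$ itself is a functor of the triangulated category up to isogeny. In particular, any two models of the same triangulated category have the same $K_n$ up to groups killed by $c^2$. For $\ZZ/q$-linear dg categories the result extends to negative $K$-groups.

Passing to $\QQ_p$ coefficients removes the factor $c$. We construct a functor from triangulated categories to spectra which recovers $K(\C C)^\wedge_p[1/p]$ for every $\C C$ killed by a power of $p$. On these categories it satisfies both of Schlichting's axioms. It carries information which is visible neither in $K(\C C)[1/p]$ nor in Weibel's homotopy $K$-theory.

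We also show that, in positive characteristic, derivator $K$-theory and the $K$-theory of strongly triangulated categories are isogenous to Waldhausen's. Hence Maltsiniotis's comparison and localization conjectures, although false as stated \cite{mtw,mr}, hold there up to bounded torsion.

The proof of the main theorem has two steps. We first attach a spectrum $\KT(\C T)$ to any triangulated category and compare it with the $K$-theory of a model after inverting $p$. This uses a resolution of a stable $\infty$-category by its Freyd envelope, which originates in work of Neeman \cite{neeman21} and was developed in \cite{klemenc,rsw,sw,efimov}. It also uses Heller's encoding of triangles by three-fold extensions \cite{heller}, see also \cite{bm}, Barwick's theorem of the heart \cite{barwick}, and homotopy invariance \cite{weibel,tabuada}. In the second step we recover the $p$-torsion. An abelian group $A$ is killed by a power of $p$ precisely when $A^{\NN}[1/p]=0$, and $K$-theory commutes with infinite products \cite{carlsson,kw}. We therefore apply the first step to the product of \emph{all} triangle functors at once. The denominator of a single element then serves for every functor and every $K$-theory class.

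This argument does not produce an explicit value of $c$, and we do not know how it must grow with $n$. We do show that $c=1$ is impossible for $n=2$, and that no $c$ works in characteristic zero.

\section{$K$-groups of triangulated categories}\label{statements}

This section contains the definitions and the statements of the main theorems. Their proofs occupy Sections \ref{tools} and \ref{proofs}.

\subsection{Models and isogenies}

Throughout, $p$ is a prime and $q$ is a power of $p$. We use Grothendieck universes, and categories whose $K$-theory is taken are small. We speak of \emph{triangle functors} between triangulated categories and of \emph{exact functors} between stable $\infty$-categories. Unless otherwise stated, $K$ denotes connective $K$-theory.

\begin{defn}
A triangulated category is \emph{killed by $q$} if $q\cdot1_X=0$ for every object $X$. A stable $\infty$-category $\C C$ is killed by $q$ if $\ho\C C$ is.
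\end{defn}

\begin{exm}
Any pretriangulated $\ZZ/q$-linear dg category is killed by $q$. So is the bounded derived category of an exact category whose morphism groups are killed by $q$, and the stable category of $\ZZ G$-lattices for a group $G$ of order $q$. Perfect modules over a Morava $K$-theory at $p$ are killed by $p$, although this model is not algebraic.
\end{exm}

A category killed by an arbitrary positive integer is the product of its primary components, and functors respect this decomposition. Hence it is enough to treat prime powers.

\begin{defn}
An abelian group is \emph{bounded} if it is killed by a power of $p$. An \emph{isogeny} is a homomorphism with bounded kernel and cokernel. A \emph{quasi-isogeny} is a map of spectra which induces an isogeny on each homotopy group.
\end{defn}

Bounded groups form a Serre class. In the quotient category, that of \emph{abelian groups up to isogeny}, the morphisms from $A$ to $B$ are $\Hom(A,B)[1/p]$. Groups such as $\ZZ/p^\infty$ and $\bigoplus_r\ZZ/p^r$ are non-trivial in this category.

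\subsection{Functoriality up to isogeny}

A thick subcategory $\C S\subset\C C$ gives rise to boundary homomorphisms $\partial\colon K_{n+1}(\C C/\C S)\to K_n(\C S)$.

\begin{thm}\label{main}
There are powers $c_0,c_1,\dots$ of $p$, depending only on $q$, and homomorphisms
$$\Phi_n\colon K_n(\C C)\To K_n(\C C'),\qquad n\geq0,$$
defined for all stable $\infty$-categories $\C C$ and $\C C'$ killed by $q$ and all triangle functors $\Phi\colon\ho\C C\to\ho\C C'$, with the following properties.
\begin{enumerate}
\item Isomorphic triangle functors induce the same homomorphisms.
\item $\Psi_n\Phi_n=c_n\cdot(\Psi\Phi)_n$ for any two composable triangle functors.
\item $(\ho F)_n=c_n\cdot K_n(F)$ for any exact functor $F\colon\C C\to\C C'$.
\item Suppose that $\Phi$ takes a thick subcategory $\C S\subset\C C$ into a thick subcategory $\C S'\subset\C C'$. Let $\Phi'$ and $\Phi''$ be the induced triangle functors between the subcategories and between the Verdier quotients, respectively. Then
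$$c_{n+1}\cdot\Phi'_n\,\partial=c_n\cdot\partial\,\Phi''_{n+1}.$$
\end{enumerate}
\end{thm}

In particular, $\Phi\mapsto\Phi_n/c_n$ extends $K_n$ to a functor on triangle functors, with values in abelian groups up to isogeny, and the long exact localization sequences are natural. The theorem is proved in Section \ref{families}.

\begin{thm}\label{negative}
For $\ZZ/q$-linear dg models, and arbitrary triangle functors, Theorem \ref{main} also holds for non-connective $K$-theory, in all degrees $n\in\ZZ$.
\end{thm}

This is proved in Section \ref{negproof}.

\subsection{A spectrum}\label{spectrum}

Let $\C T$ be any triangulated category. Its \emph{Freyd envelope} $\md\C T$ is the abelian category of finitely presented additive functors $\C T^{\mathrm{op}}\to\mathbf{Ab}$ \cite{freyd}. We identify $\C T$ with the full subcategory of representable functors, which are projective. Any triangle functor extends, uniquely up to isomorphism, to an exact functor between Freyd envelopes. Similarly, $\Sigma$ extends to an autoequivalence of $\md\C T$.

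Let $\C D(\C T)$ be the bounded derived $\infty$-category of $\md\C T$. We write $[1]$ for its shift, and keep the symbol $\Sigma$ for the autoequivalence induced by the suspension of $\C T$. Bounded complexes of objects of $\C T$ form a full stable subcategory $\St(\C T)\subset\C D(\C T)$. Let $\C L(\C T)$ be the stable $\infty$-category of pairs
$$(N,\;u\colon\Sigma N\to N[3]),\qquad N\in\C D(\C T),$$
i.e.\ the lax equalizer of $\Sigma$ and $[3]$ \cite[Definition II.1.4]{ns}.

A distinguished triangle
$$\Delta\colon\quad X\stackrel{f}\To Y\stackrel{g}\To Z\stackrel{h}\To\Sigma X$$
defines a complex $B_\Delta=(X\to Y\to Z)$ in homological degrees $2,1,0$. Its homology in $\md\C T$ is $N_\Delta=\ker f$ in degree $2$, zero in degree $1$, and $\coker g$ in degree $0$. Moreover, $h$ induces an isomorphism
\begin{equation}\label{kappa}
\kappa_\Delta\colon H_0B_\Delta\cong\ker\Sigma f=\Sigma H_2B_\Delta.
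\end{equation}
The truncation sequence of $B_\Delta$ therefore reads
$$N_\Delta[2]\To B_\Delta\To\Sigma N_\Delta\stackrel{u_\Delta}\To N_\Delta[3].$$

\begin{defn}\label{defKT}
Let $\C B(\C T)\subset\C L(\C T)$ be the smallest full stable subcategory containing the objects $(N_\Delta,u_\Delta)$ for all distinguished triangles $\Delta$. The exact functor $(N,u)\mapsto\fib(u)$ sends $(N_\Delta,u_\Delta)$ to $B_\Delta$, so it restricts to
$$\varphi\colon\C B(\C T)\To\St(\C T).$$
We define $\KT(\C T)$ to be the cofiber of $K(\varphi)$.
\end{defn}

No model is involved in this definition. A triangle functor preserves all the data used, thanks to its commutation isomorphism with $\Sigma$. Hence $\KT$ is a functor from the $(2,1)$-category of triangulated categories, triangle functors and their isomorphisms to the $\infty$-category of spectra. Clearly $\KT(0)=0$.

The following result is the first step towards Theorem \ref{main}. We prove it in Section \ref{comparisonmap}.

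\begin{thm}\label{step}
There is a map $\gamma\colon K(\C C)\to\KT(\ho\C C)$, natural in the stable $\infty$-category $\C C$. If $\C C$ is killed by $q$, it becomes an equivalence after inverting $p$.
\end{thm}

\subsection{Comparison with other $K$-theories}

An object of Waldhausen's category $S_m\C C$ has an underlying diagram $(X_{ij})_{0\leq i\leq j\leq m}$ in $\ho\C C$, with connecting morphisms $X_{jk}\to\Sigma X_{ij}$. Let $Q_m\C C$ be the category of these diagrams, whose morphisms commute with all structure maps, connecting morphisms included. Up to equivalence, it is the category of distinguished $m$-triangles of the strongly triangulated category $\ho\C C$ \cite{cts,gs}. The simplicial functors
$$S_\bullet\C C\To\ho S_\bullet\C C\To Q_\bullet\C C$$
induce maps of spectra
\begin{equation}\label{comp}
K(\C C)\To DK(\C C)\To K({}^s\!\ho\C C).
\end{equation}
The second term is the $K$-theory of the derivator of $\C C$, and the third one is Maltsiniotis's $K$-theory of the strongly triangulated category, see \cite{mtw}.

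\begin{thm}\label{others}
If $\C C$ is killed by $q$, both maps in \eqref{comp} are quasi-isogenies. Their kernels and cokernels on $\pi_n$ are killed by a power of $p$ depending only on $q$ and $n$.
\end{thm}

This theorem is more elementary than the previous ones. It is proved in Section \ref{homisog}.

\section{Applications}

\subsection{Different models of a triangulated category}

\begin{cor}\label{models}
Let $\C C$ and $\C C'$ be models of the same triangulated category, killed by $q$. There are homomorphisms $K_n(\C C)\rightleftarrows K_n(\C C')$ whose two composites are multiplication by $c_n^2$. In particular, their kernels and cokernels are killed by $c_n^2$.
\end{cor}

\begin{proof}
If $\Phi$ and $\Psi$ are inverse equivalences, then $\Psi_n\Phi_n=c_n\cdot(\mathrm{id})_n=c_n^2$ by Theorem \ref{main} (1--3), and similarly for $\Phi_n\Psi_n$.
\end{proof}

Thus the discrepancy found by Schlichting has exponent at most $c_4^2$, and this bound is valid for every other pair of models of every category killed by $p$. For example, perfect modules over the Morava $K$-theory $K(h)$ and over the formal dg algebra $\FF_p[v^{\pm1}]$, $|v|=2p^h-2$, have the same semisimple homotopy category. Their $K$-groups are therefore isogenous, with bounds independent of the height $h\geq1$.

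\subsection{$K$-theory with $p$-adic coefficients}

We write $K(-;\QQ_p)=K(-)^\wedge_p[1/p]$. For a triangulated category $\C T$, consider the triangle functor
$$t\colon\C T^{\NN}\To\C T^{\NN},\qquad(X_0,X_1,\dots)\mapsto(0,X_0,X_1,\dots),$$
and define
$$\KT(\C T;\QQ_p)=\cofib\bigl(\KT(t)-p\colon\KT(\C T^{\NN})\To\KT(\C T^{\NN})\bigr)[1/p].$$
This is again a functor from all triangulated categories to spectra.

\begin{thm}\label{padic}
For stable $\infty$-categories $\C C$ killed by a power of $p$ there is a natural equivalence
$$K(\C C;\QQ_p)\simeq\KT(\ho\C C;\QQ_p).$$
Consequently, the following two properties hold.
\begin{enumerate}
\item Agreement: $\KT(D^b(\C E);\QQ_p)\simeq K(\C E;\QQ_p)$ for any exact category $\C E$ whose morphism groups are killed by a fixed power of $p$.
\item Localization: if $\C T$ is killed by a power of $p$ and has a model, then any thick subcategory $\C S\subset\C T$ yields a cofiber sequence
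$$\KT(\C S;\QQ_p)\To\KT(\C T;\QQ_p)\To\KT(\C T/\C S;\QQ_p).$$
\end{enumerate}
\end{thm}

\begin{proof}
The Moore spectrum $S/p^\infty$ is the cofiber of the endomorphism of $\bigoplus_{\NN}S$ given by $e_i\mapsto e_{i-1}-pe_i$, where $e_{-1}=0$. For any spectrum $E$, the completion $E^\wedge_p$ is the mapping spectrum from $\Sigma^{-1}S/p^\infty$ to $E$. Hence $E^\wedge_p$ is the cofiber of $t-p$ on $\prod_{\NN}E$, where $t$ is the shift.

We have $\prod_{\NN}K(\C C)\simeq K(\C C^{\NN})$ by (K4) in Section \ref{known}, compatibly with shifts. The category $\C C^{\NN}$ is killed by the same power of $p$ as $\C C$, and its homotopy category is $(\ho\C C)^{\NN}$. The equivalence now follows from Theorem \ref{step} applied to $\C C^{\NN}$. Properties (1) and (2) follow from the Gillet--Waldhausen theorem and from (K1), respectively.
\end{proof}

\begin{exm}
Let $R=\FF_p[x^{1/p^\infty}]/(x)$, with maximal ideal $\mathfrak m$. The summand $1+\mathfrak m$ of $K_1(R)$ is a non-trivial divisible $p$-group. The group $\pi_2K(R)^\wedge_p$ surjects onto its Tate module, so
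$$\pi_2\KT(\ho\Perf R;\QQ_p)\neq0.$$
Since $\mathfrak m$ is a nil ideal, neither $K(-)[1/p]$ nor homotopy $K$-theory distinguishes $R$ from $\FF_p$. But $K_2(\FF_p;\QQ_p)=0$.
\end{exm}

\subsection{Maltsiniotis's conjectures}

Maltsiniotis conjectured that, for an exact category $\C E$, both maps in \eqref{comp} for $\C C=D^b(\C E)$ are equivalences, and that derivator $K$-theory satisfies localization \cite{cts,ktdt}. Theorem \ref{others} and (K1) give the following.

\begin{cor}
If the morphism groups of $\C E$ are killed by $q$, then $K(\C E)$ is quasi-isogenous to $DK(D^b(\C E))$ and to $K({}^sD^b(\C E))$. If $\C C$ is killed by $q$ and $\C S\subset\C C$ is thick, then the natural map
$$\cofib\bigl(DK(\C S)\to DK(\C C)\bigr)\To DK(\C C/\C S)$$
is a quasi-isogeny, and the same is true for $K({}^s\!\ho-)$.
\end{cor}

In the counterexample of \cite{mtw}, the kernel of $K_1(\C E)\to K_1({}^sD^b(\C E))$ contains the additive group of the ground field. It shows that the bounded torsion is really present in characteristic $p$, and that there is no such statement in characteristic zero.

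\subsection{A counterexample in characteristic zero}

\begin{prop}\label{counter}
Let $k=\QQ$ or $\FF_p$. There are exact functors $F,G\colon\C C\to\C C'$ between $k$-linear dg categories such that $\ho F\cong\ho G$ as triangle functors, and the image of $K_2(F)-K_2(G)$ contains an element whose order is the additive order of $1\in k$.
\end{prop}

\begin{proof}
Let $L=k(z_1,z_2)$, and let $R=L\oplus L[1]$ be the trivial square-zero extension, regarded as a simplicial commutative ring. Then $\pi_2BGL_1(R)=L$. The units $z_1$ and $z_2$ define a map $g$ from the torus $B\ZZ^2$ to $BGL_1(R)$. Let $f$ be the result of modifying $g$ on the top cell by $1\in\pi_2BGL_1(R)$.

These two maps correspond to maps of $E_1$-algebras $k[\ZZ^2]\to R$. Both induce the inclusion $k[\ZZ^2]\subset L$ on $\pi_0$, so they extend to the localization $L$. Extension of scalars gives $F,G\colon\Perf L\to\Perf R$. The category $\ho\Perf L$ consists of graded vector spaces. A triangle functor out of it is determined, up to isomorphism, by the image of $L$ together with the action of $L$ on that object. Hence $\ho F\cong\ho G$.

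Let $w\colon B\ZZ^2\to\Omega^\infty K(L)$ be the map defined by $z_1$ and $z_2$. The composites $K(F)w$ and $K(G)w$ differ on the top cell by the image $\sigma\in K_2(R)$ of $1\in\pi_2BGL_1(R)$. The top cell of the torus splits off stably, and the corresponding component $w_2\in K_2(L)$ of $w$ satisfies $K_2(F)w_2-K_2(G)w_2=\sigma$. Finally, the determinant is a retraction of $BGL_1(R)\to BGL(R)^+$. Therefore $\sigma$ has the same order as $1\in L$.
\end{proof}

For $k=\QQ$, properties (1) and (3) of Theorem \ref{main} cannot both hold with any non-zero $c_2$. For $k=\FF_p$, they force $p$ to divide $c_2$.

\section{Isogenies and nilpotent extensions}\label{tools}

Here we collect the results on $K$-theory needed later, and we prove Theorem \ref{others}.

\subsection{Known results}\label{known}

For an additive $\infty$-category $\C A$, let $\St(\C A)$ be the stable subcategory generated by the representables in the $\infty$-category of additive functors from $\C A^{\mathrm{op}}$ to spectra. If $\C A$ is an ordinary category, this is the $\infty$-category of bounded complexes, as in Section \ref{spectrum}. For a stable $\infty$-category $\C C$, the notation $\St(\C C)$ refers to its underlying additive $\infty$-category.

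\begin{enumerate}
\item[(K1)] If $\C S\subset\C C$ is thick, then $K(\C S)\to K(\C C)\to K(\C C/\C S)$ is a cofiber sequence \cite{hls}. The homotopy category of $\C C/\C S$ is $\ho\C C/\ho\C S$.
\item[(K2)] If $\C C$ has a bounded $t$-structure with heart $\C A$, then $K(\C A)\to K(\C C)$ is an equivalence \cite[Theorem 6.1]{barwick}.
\item[(K3)] If $\C A$ is an additive $\infty$-category, then $K(\St(\C A))$ is the group completion of the core $\C A^\simeq$ with respect to direct sums \cite{fontes}.
\item[(K4)] For any family of stable $\infty$-categories, $K(\prod_i\C C_i)\to\prod_iK(\C C_i)$ is an equivalence.
\item[(K5)] For any $\ZZ/q$-linear dg category $\C G$, the inclusion $\C G\to\C G[t]$ induces an equivalence on non-connective $K$-theory after inverting $p$ \cite[Theorem 1.2 (ii)]{tabuada}.
\end{enumerate}

Statement (K4) is \cite[Theorem 1.3]{kw} for non-connective $K$-theory. By cofinality, this gives the connective statement in positive degrees and injectivity on $K_0$. Surjectivity on $K_0$ holds because every class is the class of an object.

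\subsection{Homology isogenies}\label{homisog}

We call a map of spaces a \emph{homology isogeny} if it induces an isogeny on each integral homology group. Such maps satisfy the two-out-of-three property. The next two lemmas are standard, compare \cite{gh,lt}.

\begin{lem}\label{fibers}
Let $f$ be a map of spaces whose homotopy fibers are all simply connected, or are all of the form $K(A,1)$ with $A$ abelian. If a single power of $p$ kills all homotopy groups of all fibers, then $f$ is a homology isogeny.
\end{lem}

\begin{proof}
The tensor and torsion products of a bounded group with any group are bounded. A bounded group $A$ is a direct sum of cyclic groups of bounded order, so the reduced homology groups of $K(A,1)$ are bounded, by the K\"unneth formula. Hence the Hurewicz theorem modulo bounded groups holds \cite{serre}.

Choose a fiber over each component of the target, and let $P$ be their product. By the above, each reduced homology group of $P$ is bounded. Each fiber is a retract of $P$, so its reduced homology is bounded, in each degree, independently of the fiber. The Serre spectral sequence finishes the proof.
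\end{proof}

\begin{lem}\label{completion}
Homology isogenies are closed under finite products and geometric realizations. A map of $E_\infty$-monoids which is a homology isogeny induces a quasi-isogeny between their group completion spectra.
\end{lem}

\begin{proof}
The first claim follows from the K\"unneth formula and the first quadrant spectral sequence of a simplicial space. Hence a map $f$ as in the second claim induces homology isogenies on all iterated bar constructions. In a range of degrees which increases with the number of iterations, these compute the homology of the group completion spectra. The cofiber $E$ of the map of spectra is therefore connective and has bounded homology groups. The Atiyah--Hirzebruch spectral sequence $H_i(E;\pi_jS)\Rightarrow\pi_{i+j}E$ shows that its homotopy groups are bounded.
\end{proof}

\begin{cor}\label{truncation}
If $\C C$ is killed by $q$, the functor $\pi\colon\St(\C C)\to\St(\ho\C C)$ induces a quasi-isogeny on $K$-theory.
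\end{cor}

\begin{proof}
The fiber of $\C C^\simeq\to\iso(\ho\C C)$ over $X$ is simply connected, with $\pi_{j+1}=\Hom_{\ho\C C}(\Sigma^jX,X)$ for $j\geq1$. Now use Lemmas \ref{fibers} and \ref{completion} and (K3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{others}]
Let $\C T=\ho\C C$. Fix $m\geq1$, and let $\C F$ be the category of sequences $X_1\to\cdots\to X_m$ in $\C T$. Keeping only the objects $X_j=X_{0j}$ defines functors
$$(S_m\C C)^\simeq\To\iso(\ho S_m\C C)\To\iso(Q_m\C C)\To\iso(\C F).$$
We claim that they are all homology isogenies.

The $\infty$-category $S_m\C C$ is equivalent to that of sequences $X_1\to\cdots\to X_m$ in $\C C$. Its mapping spectra fit into fiber sequences
$$\hom(X,X')\To\prod_j\hom(X_j,X_j')\To\prod_j\hom(X_j,X'_{j+1}).$$
Hence $S_m\C C$ is killed by $q^2$, and the first map is a homology isogeny by Lemma \ref{fibers}. The fiber sequences also show that the essentially surjective functor $\ho S_m\C C\to\C F$ is full, and that its kernel is the image of $\prod_j\C T(\Sigma X_j,X'_{j+1})$. Postcomposition with a morphism acts on this group through the components of the morphism, so the kernel is a square-zero ideal.

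It follows that $Q_m\C C\to\C F$ is full and essentially surjective as well. Let $u\colon X\to X'$ and $u'\colon X'\to X''$ be in its kernel, and consider the triangle
$$X'_{0i}\To X'_{0j}\stackrel{a}\To X'_{ij}\stackrel{b}\To\Sigma X'_{0i}.$$
We have $bu_{ij}=0$, so $u_{ij}$ factors through $a$. Also $u'_{ij}a=0$. Hence $u'u=0$.

A full and essentially surjective additive functor with square-zero kernel $I$ is bijective on isomorphism classes. It is surjective on automorphism groups, with kernels $1+I(X,X)\cong I(X,X)$. Lemma \ref{fibers} therefore applies to both functors to $\iso(\C F)$, and the claim follows by two-out-of-three.

The suspensions of the three spectra in \eqref{comp} are the group completions of $|(S_\bullet\C C)^\simeq|$, $|\iso(\ho S_\bullet\C C)|$ and $|\iso(Q_\bullet\C C)|$ with respect to direct sums. By Lemma \ref{completion}, both maps are quasi-isogenies.

Finally, suppose that the exponent of one of the kernels or cokernels on $\pi_n$ were unbounded along a sequence of categories $\C C_i$ killed by $q$. Each $\C C_i$ is a retract of $\prod_i\C C_i$, which is also killed by $q$. The corresponding group for the product would then be unbounded, a contradiction.
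\end{proof}

\subsection{Nilpotent twisted endomorphisms}

Let $\C N(\C T)\subset\C L(\C T)$ be the smallest full stable subcategory containing the objects $(N,0)$ for $N\in\md\C T$. The exact functor $N\mapsto(N,0)$ takes all of $\C D(\C T)$ to $\C N(\C T)$.

\begin{lem}\label{nil}
If $\C T$ is killed by $q$, then $K(\C D(\C T))\to K(\C N(\C T))$ becomes an equivalence after inverting $p$. The same holds for non-connective $K$-theory.
\end{lem}

\begin{proof}
A model of $\C D(\C T)$ is the $\ZZ/q$-linear dg category $\C G_0$ of right bounded complexes of objects of $\C T$ with bounded homology. Both $\Sigma$ and $[3]$ are dg endofunctors of $\C G_0$. The lax equalizer is then modeled by the dg category whose objects are pairs $(N,u)$, with $u$ closed of degree $0$, and whose morphism complexes are the mapping fibers of
$$\Hom(N,N')\To\Hom(\Sigma N,N'[3]),\qquad f\mapsto u'\circ\Sigma f-f[3]\circ u.$$

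Let $\C G$ be the full dg subcategory on the objects $(N,0)$. Its pretriangulated hull is $\C N(\C T)$, and its morphism complexes split as
$$\Hom(N,N')\oplus\Hom(\Sigma N,N'[3])[-1].$$
The second summands form a square-zero ideal. Multiplying them by $t$ therefore defines a dg functor $\C G\to\C G[t]$. Its value at $t=1$ is the identity, and its value at $t=0$ is the composite $\C G\to\C G_0\to\C G$ of the projection and the inclusion. By (K5), the inclusion $\C G_0\to\C G$ induces an equivalence on non-connective $K$-theory after inverting $p$.

This also proves the connective statement in positive degrees. On $K_0$ the map is split injective, and it is surjective because the objects $(N,0)$ generate $\C N(\C T)$.
\end{proof}

\section{From models to triangle functors}\label{proofs}

We first express the $K$-theory of a model as a cofiber which resembles Definition \ref{defKT}. We then compare the two cofibers, and finally apply the comparison to families. Until Section \ref{families}, $\C C$ is a stable $\infty$-category and $\C T=\ho\C C$.

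\subsection{A resolution by the Freyd envelope}

The following is a special case of a known result on exact $\infty$-categories \cite{neeman21,klemenc,rsw,sw,efimov}. We recall the proof, since we need the description of the objects involved.

\begin{prop}\label{resolution}
There is a natural thick subcategory $\Ac(\C C)\subset\St(\C C)$ whose Verdier quotient is $\C C$. It has a bounded $t$-structure with heart $\md\C T$. Hence there is a natural cofiber sequence
$$K(\md\C T)\To K(\St(\C C))\To K(\C C).$$
\end{prop}

\begin{proof}
Let $\C P=\Ind\St(\C C)$ be the $\infty$-category of additive functors from $\C C^{\mathrm{op}}$ to spectra. It carries the pointwise $t$-structure, whose heart is the category of all additive functors $\C T^{\mathrm{op}}\to\mathbf{Ab}$. The representable functors are $\nu X=\tau_{\geq0}\hom(-,X)$, and $\hom(\nu X,E)=E(X)$ for $E\in\C P$.

Given a cofiber sequence $\Delta\colon X\to Y\stackrel{g}\to Z$ in $\C C$, let $M_\Delta\in\St(\C C)$ be the total cofiber of
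$$\nu X\To\nu Y\To\nu Z.$$
Since $\nu X$ is the connective cover of the fiber of $\nu g$, the object $M_\Delta$ lies in the heart, where it is the cokernel of $\C T(-,g)$. Every object of $\md\C T$ arises in this way.

Let $\Ac(\C C)\subset\C P$ consist of the bounded objects with homotopy in $\md\C T$. As $\md\C T$ is closed under kernels, cokernels and extensions, this is a thick subcategory with a bounded $t$-structure and heart $\md\C T$. It is generated by the objects $M_\Delta$, so it is contained in $\St(\C C)$. An exact functor $F$ takes $M_\Delta$ to $M_{F\Delta}$, which gives naturality.

An object of $\C P$ is right orthogonal to all shifts of all $M_\Delta$ if and only if it is an exact functor. The quotient of $\C P$ by $\Ind\Ac(\C C)$ is therefore $\Ind\C C$, and the quotient functor takes $\nu X$ to $X$. By \cite[Proposition I.3.5]{ns}, the functor $\St(\C C)/\Ac(\C C)\to\Ind\C C$ is fully faithful. Its image is generated by the objects of $\C C$, so it is $\C C$. The cofiber sequence follows from (K1) and (K2).
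\end{proof}

\subsection{The comparison map}\label{comparisonmap}

Write $\iota\colon\md\C T\to\St(\C C)$ for the inclusion of the heart of $\Ac(\C C)$. Recall the functor $\pi\colon\St(\C C)\to\St(\C T)$ of Corollary \ref{truncation}. It takes $\nu X$ to $X$, hence
\begin{equation}\label{piM}
\pi\iota(M_\Delta)\simeq B_\Delta,
\end{equation}
naturally in the cofiber sequence $\Delta$. In particular $H_0\pi\iota(M)\cong M$, naturally in $M$.

\begin{lem}\label{section}
There is a commutative square, natural in $\C C$,
$$\xymatrix{\md\C T\ar[r]^-{\iota}\ar[d]_s&\St(\C C)\ar[d]^\pi\\
\C B(\C T)\ar[r]^-{\varphi}&\St(\C T)}$$
where $s$ takes short exact sequences to cofiber sequences and $s(M_\Delta)\simeq(N_\Delta,u_\Delta)$. The composite of $s$ with the projection $(N,u)\mapsto N$ is isomorphic to $\Sigma^{-1}$.
\end{lem}

\begin{proof}
Truncation identifies the objects $B\in\C D(\C T)$ whose homology is concentrated in degrees $0$ and $2$ with morphisms $H_0B\to(H_2B)[3]$, and this is an equivalence of $\infty$-categories. Therefore the full subcategory of $\C L(\C T)$ on the pairs $(N,u)$ with $N\in\md\C T$ is equivalent, via $\fib(u)$, to the $\infty$-category of such objects $B$ equipped with an isomorphism $H_0B\cong\Sigma H_2B$. To construct $s$, it is thus enough to give a natural isomorphism
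$$\kappa_M\colon H_0\pi\iota(M)\cong\Sigma H_2\pi\iota(M)$$
in the ordinary category $\md\C T$.

Choose $\Delta$ with $M\cong M_\Delta$, and define $\kappa_M$ by \eqref{piM} and \eqref{kappa}. Consider a morphism $v\colon M_\Delta\to M_{\Delta'}$. Since representables are projective, $v$ is induced by a commutative square in $\C T$ from $Y\to Z$ to $Y'\to Z'$. Lift this square to $\C C$ and take fibers. We obtain a morphism of cofiber sequences $\Delta\to\Delta'$ which induces $v$. By \eqref{piM}, $\pi\iota(v)$ is represented by the underlying chain map $B_\Delta\to B_{\Delta'}$. This chain map is part of a morphism of triangles, so it commutes with $\kappa_\Delta$ and $\kappa_{\Delta'}$. Hence $\kappa_M$ is independent of the choice of $\Delta$ and natural in $M$.

Exact functors preserve cofiber sequences, so they preserve $\kappa$. No further coherence is required for naturality in $\C C$, because $\kappa$ lives in an ordinary category.

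By construction $s(M_\Delta)\simeq(N_\Delta,u_\Delta)$, so $s$ lands in $\C B(\C T)$. Its projection to $\C D(\C T)$ is $M\mapsto H_2\pi\iota(M)\cong\Sigma^{-1}M$. This projection detects cofiber sequences, which proves the remaining claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
Apply $K$ to the square of Lemma \ref{section} and take horizontal cofibers. By Proposition \ref{resolution}, this defines a natural map $\gamma\colon K(\C C)\to\KT(\C T)$. Assume that $\C C$ is killed by $q$. By Corollary \ref{truncation}, it only remains to show that $K(s)$ becomes an equivalence after inverting $p$.

By Lemma \ref{section}, the functor $s\Sigma$ has the form $N\mapsto(N,\theta_N)$ for a natural transformation $\theta\colon\Sigma\to[3]$ between functors $\md\C T\to\C D(\C T)$. Exact functors out of $\C D(\C T)$ are the same as functors out of $\md\C T$ taking short exact sequences to cofiber sequences \cite{klemenc}. Hence $\theta$ extends to $\C D(\C T)$, and we can define an exact functor
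$$e\colon\C L(\C T)\To\C L(\C T),\qquad(N,u)\mapsto(N,u+\theta_N).$$
It is an equivalence, whose inverse subtracts $\theta$.

For $N\in\md\C T$ we have $e(N,0)\simeq s(\Sigma N)$. Every distinguished triangle of $\C T$ is isomorphic to one coming from a cofiber sequence of $\C C$. Therefore the objects $s(M)$ are, up to equivalence, exactly the generators of $\C B(\C T)$. It follows that $e$ restricts to an equivalence $\C N(\C T)\simeq\C B(\C T)$, and that $s\Sigma$ is the composite
$$\md\C T\To\C D(\C T)\To\C N(\C T)\stackrel{e}\To\C B(\C T).$$
The first functor induces an equivalence on $K$-theory by (K2). The second one does so after inverting $p$, by Lemma \ref{nil}.
\end{proof}

\subsection{Families of triangle functors}\label{families}

All stable $\infty$-categories in this section are killed by $q$. Put $G_n(\C T)=\pi_n\KT(\C T)[1/p]$. A product $\prod_{i\in I}\C C_i$ is again killed by $q$, and its homotopy category is the product of the homotopy categories. Theorem \ref{step} and (K4) give an isomorphism
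\begin{equation}\label{product}
G_n\Bigl(\prod_{i\in I}\ho\C C_i\Bigr)\cong\Bigl(\prod_{i\in I}K_n(\C C_i)\Bigr)[1/p].
\end{equation}
The order of the two operations on the right matters. A family $(x_i)$ vanishes there if and only if \emph{one} power of $p$ kills \emph{all} the elements $x_i$.

By \eqref{product}, a family of triangle functors $\Phi_i\colon\ho\C C_i\to\ho\C C_i'$ induces a homomorphism
$$[\Phi_\bullet]_n\colon\Bigl(\prod_{i\in I}K_n(\C C_i)\Bigr)[1/p]\To\Bigl(\prod_{i\in I}K_n(\C C'_i)\Bigr)[1/p].$$

\begin{lem}\label{bracket}
These homomorphisms have the following properties.
\begin{enumerate}
\item[(a)] They depend only on the isomorphism classes of the $\Phi_i$, and they are compatible with composition.
\item[(b)] If $\Phi_i=\ho F_i$ for all $i$, then $[\Phi_\bullet]_n$ is induced by $\prod_iK_n(F_i)$.
\item[(c)] They commute with reindexing along any map of sets $J\to I$.
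\item[(d)] If each $\Phi_i$ is as in Theorem \ref{main} (4), then $[\Phi'_\bullet]_n\,\partial=\partial\,[\Phi''_\bullet]_{n+1}$, where $\partial$ is induced by the product of the boundary homomorphisms.
\end{enumerate}
\end{lem}

\begin{proof}
Property (a) is the functoriality of $G_n$, and (b) is the naturality of $\gamma$. A map $\rho\colon J\to I$ induces an exact functor $\prod_i\C C_i\to\prod_j\C C_{\rho(j)}$. On homotopy categories, it intertwines $\prod_i\Phi_i$ and $\prod_j\Phi_{\rho(j)}$. Hence (c) also follows from the naturality of $\gamma$.

For (d), note that a thick subcategory $\C S$ of a triangulated category $\C T$ gives a map
$$\cofib\bigl(\KT(\C S)\to\KT(\C T)\bigr)\To\KT(\C T/\C S),$$
natural with respect to triangle functors of pairs. If $\C T$ is killed by $q$ and has a model, this map is an equivalence after inverting $p$, by (K1) and Theorem \ref{step}. We obtain boundary homomorphisms $G_{n+1}(\C T/\C S)\to G_n(\C S)$ which are natural for triangle functors and correspond under $\gamma$ to those of $K$-theory. Verdier quotients commute with products, by the calculus of fractions. Applying the above to the product pairs gives (d).
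\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $n$. Let $I$ be the set of all pairs $(\Phi,x)$, where $\Phi\colon\ho\C C\to\ho\C C'$ is a triangle functor as in the statement and $x\in K_n(\C C)$. This set, like the other index sets below, is small in the next universe, where we apply the previous results.

There is a tautological family of triangle functors indexed by $I$, and a tautological element $(x)_{(\Phi,x)\in I}$ in the product of the $K$-groups of their sources. Write the image of this element under $[\Phi_\bullet]_n$ as a fraction
$$p^{-d_n}\cdot\bigl(f^n_\Phi(x)\bigr)_{(\Phi,x)\in I}.$$
This defines an integer $d_n\geq0$ and, for each $\Phi$, a map of sets $f^n_\Phi\colon K_n(\C C)\to K_n(\C C')$. Any family of pairs $(\Phi_j,x_j)_{j\in J}$ is obtained from the tautological one by reindexing. By Lemma \ref{bracket} (c),
\begin{equation}\label{universal}
[\Phi_\bullet]_n\bigl((x_j)_j\bigr)=p^{-d_n}\cdot\bigl(f^n_{\Phi_j}(x_j)\bigr)_j.
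\end{equation}

Consider the following five kinds of elements:
\begin{gather*}
f^n_\Phi(x+y)-f^n_\Phi(x)-f^n_\Phi(y),\\
f^n_\Phi(x)-f^n_{\widetilde\Phi}(x)\quad\text{for }\Phi\cong\widetilde\Phi,\\
f^n_\Psi f^n_\Phi(x)-p^{d_n}f^n_{\Psi\Phi}(x),\\
f^n_{\ho F}(x)-p^{d_n}K_n(F)(x),\\
p^{d_{n+1}}f^n_{\Phi'}(\partial x)-p^{d_n}\partial f^{n+1}_{\Phi''}(x).
\end{gather*}
For each kind, let $J$ be the set of all its instances. For example, in the third line $J$ is the set of all triples $(\Psi,\Phi,x)$. By \eqref{universal}, the resulting $J$-indexed family vanishes in the product after inverting $p$. For the first line, this is the additivity of $[\Phi_\bullet]_n$. For the second and third it is Lemma \ref{bracket} (a), for the fourth it is (b), and for the fifth it is (d). Hence there is a single integer $e_n\geq0$ such that $p^{e_n}$ kills every element of these five kinds.

Define
$$\Phi_n=p^{e_n}f^n_\Phi,\qquad c_n=p^{d_n+e_n}.$$
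The first line shows that $\Phi_n$ is a homomorphism. The second and fourth lines give (1) and (3). For (2), the additivity of $\Psi_n$ and the third line give
$$\Psi_n\Phi_n(x)=p^{e_n}\Psi_n(f^n_\Phi(x))=p^{2e_n}f^n_\Psi f^n_\Phi(x)=p^{2e_n+d_n}f^n_{\Psi\Phi}(x)=c_n\cdot(\Psi\Phi)_n(x).$$
Finally, $c_{n+1}\Phi'_n\partial(x)-c_n\partial\Phi''_{n+1}(x)$ is $p^{e_n+e_{n+1}}$ times the element in the fifth line, so it vanishes. This is (4).
\end{proof}

\subsection{Negative degrees}\label{negproof}

\begin{proof}[Proof of Theorem \ref{negative}]
In this proof $K$ denotes non-connective $K$-theory, also in the definition of $\KT$. Properties (K1) and (K4) remain true. Products, thick subcategories and Verdier quotients of $\ZZ/q$-linear dg categories are again of this kind. By Section \ref{families}, it is therefore enough to produce a natural equivalence $K(\C C)[1/p]\simeq\KT(\ho\C C)[1/p]$ for such $\C C$.

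Extend $\iota$ and $s$ to exact functors on $\C D(\C T)$. We obtain natural maps
$$K(\C C)\longleftarrow\cofib\bigl(K(\C D(\C T))\to K(\St(\C C))\bigr)\To\KT(\C T).$$

Efimov proved that, for any stable $\infty$-category with a bounded $t$-structure, the realization functor from the derived category of the heart induces an equivalence on homotopy $K$-theory \cite[Theorem 0.1]{efimov}. This applies to $\C D(\C T)\to\Ac(\C C)$. Both categories are $\ZZ/q$-linear, the second one because it consists of dg modules over the connective cover of $\C C$. By (K5), their $K$-theory agrees with their homotopy $K$-theory after inverting $p$. Hence the left map becomes an equivalence after inverting $p$.

The proof of Theorem \ref{step} applies to the right map. Indeed, Lemma \ref{nil} covers non-connective $K$-theory. Corollary \ref{truncation} also extends, because a connective ring spectrum and its $\pi_0$ have the same $K_n$ for $n\leq0$ \cite[Lemma 2.4]{lt}, and $K$-theory commutes with filtered colimits.
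\end{proof}

\end{document}
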